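# Dyadic Barcodes and the Edit Distance Between Treegrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** The elder rule turns a treegram, or merge tree, into a barcode. Barcodes are stable and easy to compare, but they forget how clusters are nested. We ask how faithful an efficient and stable comparison of treegrams can be, and answer this almost exactly for the universal $\ell^1$-metric. Up to a factor of 3, this metric is an edit distance between unordered trees. We approximate it, and the classical unit-cost edit distance between arbitrary unordered labelled trees, within a factor $2^{O(\sqrt{\log n\log\log n})}$ in deterministic polynomial time. We also show that both distances are NP-hard to approximate within any constant. For some $c>0$, neither has a polynomial-time $2^{c\sqrt{\log n}}$-approximation unless NP has quasi-polynomial algorithms. To our knowledge, the previous bounds for unordered tree edit distance were a ratio proportional to the height and hardness for one fixed constant.

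## 1 Introduction

A treegram records how clusters appear and merge as a parameter grows. Single-linkage dendrograms and merge trees of scalar fields are examples. A metric space equipped with a real-valued function, called an *augmented metric space*, gives one treegram for each line of positive slope in its parameter plane. Cai, Kim, Mémoli and Wang [7] encode the barcodes of all these treegrams in their *elder-rule-staircode*. A decorated version encodes the treegrams themselves. Their last two open problems ask for stable metrics on such summaries and for a measure of how faithful the summaries are.

These two demands conflict already for a single dendrogram. The dendrograms $(((a,b),c),d)$ and $((a,b),(c,d))$, with merges at times $1,2,3$, have the same barcode. Recording which branch absorbs which separates them, but such records can change abruptly under small perturbations.

There is a canonical benchmark. Among all distances between merge trees that are stable under $\ell^1$-perturbations of a filtration, there is a largest one, $d_1$, introduced by Cardona, Curry, Lam and Lesnick [8]. The question is how close to $d_1$ an efficient computation can come. This turns out to be a case of a much older problem: approximating the edit distance between unordered trees [19, 20].

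**Our contributions.** We determine the answer to both problems, up to a factor $O(\sqrt{\log\log n})$ in the exponent.

**Theorem 1.1.** *Consider either the unit-cost edit distance between rooted, unordered, labelled trees with at most $n$ nodes, or the distance $d_1$ between treegrams on at most $n$ points.*

*(a) The distance can be approximated within a factor $2^{O(\sqrt{\log n\log\log n})}$ in deterministic polynomial time.*

*(b) Approximating it within any constant factor is NP-hard. There is $c>0$ such that no polynomial-time algorithm approximates it within $2^{c\sqrt{\log n}}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(N^{O(\log N)})$. For $d_1$, both statements hold already for dendrograms.*

The algorithm rests on a summary that we call the *dyadic barcode*. Like the elder rule, it cuts a tree into paths. The cuts are governed by size instead of age, and each bar remembers what hangs from it. Matching distances between dyadic barcodes recover the edit distance within a logarithmic factor (Theorem 3.4). Comparing two bars reduces to comparing forests of much smaller trees (Proposition 4.2).

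Part (a) applies to every fibered treegram of an augmented metric space, and so to decorated staircodes line by line. Part (b) applies even when the function is constant. Our results concern $\ell^1$-stability; they do not decide the $\ell^\infty$-inequalities proposed in [7].

**More on related work.** Unordered tree edit distance is NP-hard [20] and MAX SNP-hard [19]. For trees of height $h$ it has an $O(h)$-approximation [2, 9], and $h$ can be linear in $n$. Polylogarithmic ratios are known for a different distance, on ordered trees, in which a whole subtree may be moved at unit cost [10].

Several distances used for merge trees achieve polynomial time by restricting the admissible matchings [14, 16]. Such restrictions lose stability; see [17]. Computing $d_1$ exactly is NP-hard [6], and we know of no earlier approximation guarantee for it. Its $\ell^\infty$-analogue is the interleaving distance [11], whose approximation is studied in [1].

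We use several familiar ideas. The dynamic program combines bipartite matching, as in Zhang's constrained edit distance [18], with heavy paths [15]. The balance between depth and loss in the recursion resembles that of Ostrovsky and Rabani for strings [12]. Amplifying a hardness gap by substituting an instance into itself is also classical; see for example [3].

**Outline.** Section 2 introduces the distances and relates them. Section 3 develops dyadic barcodes. Sections 4 and 5 prove parts (a) and (b) of Theorem 1.1. Section 6 lists open problems. The proofs for Section 2 are in Appendix A.

## 2 Preliminaries

Section 2.1 recalls the edit distance between forests. Section 2.2 expresses the comparison of treegrams in these terms. Logarithms are in base 2.

### 2.1 Edit distance between forests

All forests are finite, rooted, unordered and node-labelled. We write $|F|$ for the number of nodes and $F+G$ for disjoint union. The *subtree* $F_v$ consists of $v$ and all its descendants, and the *size* of $v$ is $|F_v|$. *Deleting* a node gives its children to its parent, or makes them roots if it has no parent. Insertion is the inverse operation.

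**Definition 2.1 (Alignments).** An *alignment* of $F$ and $G$ is a label-preserving partial bijection $M$ between their nodes such that, for all $(v,w),(v',w')\in M$, the node $v$ is an ancestor of $v'$ if and only if $w$ is an ancestor of $w'$. Its *cost* is $|F|+|G|-2|M|$. Let $d(F,G)$ be the least cost of an alignment.

Composing alignments proves the triangle inequality. It follows that $d(F,G)$ is the least number of deletions and insertions that turn $F$ into $G$. The classical unit-cost edit distance also allows relabelling at cost 1, so it lies between $d/2$ and $d$. We therefore work with $d$.

### 2.2 Treegrams and the universal $\ell^1$-metric

A *treegram* $\theta$ on a finite set $X$ assigns to each $t\in\mathbb R$ a partition $\theta(t)$ of a subset of $X$. Blocks only grow and merge as $t$ increases. The assignment is right-continuous, empty for small $t$, and equal to $\{X\}$ for large $t$ [7, Section 4.1]. In computations, the times at which it changes are rational.

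The *merge tree* of $\theta$ is the family of sets $\theta(t)$, with the maps given by containment of blocks. A *dendrogram* is a treegram that is empty for $t<0$ and consists of all singletons at $t=0$.

Let $f$ be a function on the vertices and edges of a finite connected graph. Call it *monotone* if its value on each edge is at least its values on the endpoints. The components of its sublevel graphs then form a treegram $\theta_f$.

**Definition 2.2 (Universal $\ell^1$-metric [8]).** The distance $d_1$ is the largest pseudometric on isomorphism classes of merge trees such that $d_1(\theta_f,\theta_g)\le\|f-g\|_1$ for all monotone $f,g$ on a common graph. The norm sums over vertices and edges.

This is also called the 1-presentation distance. We use the following combinatorial substitute.

**Definition 2.3 (Edit distance between treegrams).** An *alignment* of $\theta$ and $\theta'$ is a piecewise constant family of partial bijections $M_t$ between $\theta(t)$ and $\theta'(t)$ that respects containment. That is, if $t\le u$, $(C,C')\in M_t$ and $(D,D')\in M_u$, then $C\subseteq D$ if and only if $C'\subseteq D'$. Put
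$$d_E(\theta,\theta')=\min_M\int_{\mathbb R}\big(|\theta(t)|+|\theta'(t)|-2|M_t|\big)\,dt .$$

**Proposition 2.4.** *We have $d_1\le d_E\le 3d_1$.*

**Proposition 2.5.** *Let $\theta,\theta'$ be treegrams on at most $n$ points.*

*(i) If they change only at integers in $[0,T]$, then $d_E(\theta,\theta')=d(F,G)$ for explicit trees $F,G$ with at most $nT+1$ nodes.*

*(ii) In general, one can compute in polynomial time trees $F,G$ with $n^{O(1)}$ nodes and a number $\lambda$ such that $d_E(\theta,\theta')\le\lambda\, d(F,G)\le 2d_E(\theta,\theta')$.*

Thus it suffices to prove Theorem 1.1(a) for $d$, and Theorem 1.1(b) for $d_E$ on dendrograms with suitably bounded integer times.

## 3 Dyadic barcodes

We first show that $d$ comes from a norm on an abelian group. We then split each forest into bars in this group.

**Lemma 3.1 (Cancellation).** *For all forests $F,G,H$, we have $d(F+H,G+H)=d(F,G)$.*

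*Proof.* The inequality $\le$ is clear. Let $M$ align $F+H$ with $G+H$, and identify the two copies of $H$. Starting from $v\in F$, apply $M$ repeatedly. By injectivity the orbit does not cycle, so it reaches $G$ or stops at a node outside the domain of $M$. In the first case, match $v$ with the node reached. This defines a label-preserving partial bijection $M'$.

Distinct unmatched nodes of $F$ lead to distinct nodes of $F+H$ outside the domain of $M$. The same argument applies to $G$ and $M^{-1}$. So $M'$ leaves no more nodes unmatched than $M$ does.

Suppose $v$ is an ancestor of $v'$ and both are matched by $M'$. Their successive images remain ancestor and descendant, so they lie in a common tree. The two orbits therefore reach $G$ at the same step, and $M'(v)$ is an ancestor of $M'(v')$. The converse follows by using $M^{-1}$. ∎

Let $\mathcal Z$ be the free abelian group on the isomorphism classes of labelled trees. By Lemma 3.1, the formula
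$$\|F-G\|:=d(F,G)$$
is well defined on $\mathcal Z$. Disjoint unions of alignments give $\|z+z'\|\le\|z\|+\|z'\|$.

Fix an integer $s\ge0$. A node is *big* if its size exceeds $s$, and *small* otherwise. Let $\pi_sF$ be obtained by deleting all big nodes. It consists of the maximal subtrees of size at most $s$. The map $\pi_s$ extends to an endomorphism of $\mathcal Z$.

**Lemma 3.2.** *An alignment of cost $m$ has at most $m$ pairs consisting of one big and one small node. Consequently $\|\pi_sz\|\le2\|z\|$ for all $z\in\mathcal Z$.*

*Proof.* Consider the pairs $(v,w)$ with $v\in F$ big and $w\in G$ small, and take a highest such pair. The tree $F_v$ has at least $s$ small nodes, since the proper descendants of a lowest big node are small. So it has at most $|F_v|-s$ big nodes. It also has at least $|F_v|-|G_w|\ge|F_v|-s$ unmatched nodes.

The trees $F_v$ for the highest pairs are disjoint, and they contain the big nodes of all the pairs under consideration. Hence there are at most as many such pairs as unmatched nodes of $F$. Exchanging $F$ and $G$ proves the first claim.

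For the second claim, restrict an optimal alignment to its pairs of small nodes. At most $2m$ small nodes are then unmatched. ∎

Put $s_j=2^j$ for $j\ge0$, and $s_j=0$ for $j<0$.

**Definition 3.3 (Dyadic barcode).** The *bar* of a tree $a$ with $s_{j-1}<|a|\le s_j$ is
$$\bar a=a-\pi_{s_{j-1}}a\in\mathcal Z .$$
Let $\mathcal B_j(F)$ be the multiset of bars of those trees of $\pi_{s_j}F$ whose size exceeds $s_{j-1}$. The *dyadic barcode* of $F$ is the sequence $(\mathcal B_j(F))_{j\ge0}$.

The nodes of $a$ of size greater than $s_{j-1}$ form a path from its root. The norm $\|\bar a\|$ is the number of nodes on this path: deleting them suffices, and the difference in size is a lower bound.

Let $W_j(F,G)$ be the least value of $\sum\|z-z'\|$ over bijections $z\mapsto z'$ between $\mathcal B_j(F)$ and $\mathcal B_j(G)$, where both multisets may be padded with zeros. This is the usual 1-Wasserstein construction. It satisfies the triangle inequality.

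**Theorem 3.4 (Stability and faithfulness).** *If all trees of $F$ and $G$ have size at most $s_J$, then*
$$d(F,G)\le\sum_{j=0}^JW_j(F,G),\qquad\text{and}\qquad W_j(F,G)\le6\,d(F,G)\ \text{ for every }j.$$

*Proof.* The elements of $\mathcal B_j(F)$ sum to $\pi_{s_j}F-\pi_{s_{j-1}}F$. Hence all the bars of $F$ sum to $F$. The first inequality is now the triangle inequality in $\mathcal Z$.

For the second, it suffices to treat the deletion of one node. Write $t=s_j$ and $s=s_{j-1}$.

First suppose that all trees have size at most $t$. The deletion turns one tree $a$ into a forest $a'$ with fewer than $t$ nodes. At most one tree of $a'$ has size greater than $s$. Up to zeros, the only change to $\mathcal B_j$ is therefore that $a-\pi_sa$ is replaced by $a'-\pi_sa'$. By Lemma 3.2 this costs at most $3\|a-a'\|=3$.

Now let $G$ be obtained from an arbitrary $F$ by deleting $x$. At most one proper ancestor $y$ of $x$ has size $t+1$ in $F$. Deleting $x$ from $\pi_tF$, if it is present, gives the same forest as deleting $y$ from $\pi_tG$, if it exists. Since $\mathcal B_j(F)=\mathcal B_j(\pi_tF)$, and likewise for $G$, two applications of the first case give $W_j(F,G)\le6$. ∎

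## 4 Computation and algorithms

Theorem 3.4 reduces the problem to estimating distances between bars. Section 4.1 describes the recursion. Section 4.2 proves the proposition on which it depends.

### 4.1 Algorithm

**Theorem 4.1.** *For forests with at most $n$ nodes, the distance $d$ can be approximated within $2^{O(\sqrt{\log n\log\log n})}$ in deterministic polynomial time.*

An *$\alpha$-estimate* of a number $x\ge0$ is a number in $[x,\alpha x]$.

**Proposition 4.2.** *Fix a threshold $s$, and suppose that $F$ and $G$ each have at most $B=2^b$ lowest big nodes. Suppose a procedure $\Phi$ returns an $\alpha$-estimate of $d(P,Q)$ whenever $P$ and $Q$ are unions of trees of $\pi_sF$ and of $\pi_sG$, respectively. Then one can compute a*
$$\max\{243B^3,\ 3(2b+1)\alpha\}\text{-estimate}$$
*of $d(F,G)$. The running time and the number of calls to $\Phi$ are polynomial in $|F|+|G|$, independently of $B$.*

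The point is that the large factor $B^3$ does not multiply $\alpha$.

*Proof of Theorem 4.1.* Let $\mathcal S$ be the collection of the at most $2n$ subtrees of the two inputs. Put $J=\lceil\log n\rceil$, and fix an integer $b\ge2$. For $j=0,\dots,J$ in turn, we tabulate $\beta_j$-estimates of $\|\bar a-\bar a'\|$ for all $a,a'\in\mathcal S$ with sizes in $(s_{j-1},s_j]$. The bounds $\beta_j$ will be nondecreasing, and we put $\beta_j=1$ for $j<0$.

Suppose the tables up to index $i$ are available. Let $P,Q$ be forests whose trees belong to $\mathcal S$ and have size at most $s_i$. The norms of their bars are known exactly. Minimum-cost bipartite matching therefore gives a $\beta_i$-estimate of $W_j(P,Q)$ for each $j\le i$. By Theorem 3.4, the sum $\Phi_i(P,Q)$ of these estimates is a $6(J+1)\beta_i$-estimate of $d(P,Q)$. For $i<0$ both forests are empty, and we set $\Phi_i=0$.

To fill table $j$, observe that
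$$\|\bar a-\bar a'\|=d\big(a+\pi_{s_{j-1}}a',\ a'+\pi_{s_{j-1}}a\big).$$
Both forests on the right consist of trees from $\mathcal S$ and have at most $2^{j+1}$ nodes. With threshold $s=s_{j+1-b}$, each has at most $B=2^b$ lowest big nodes, because these have disjoint subtrees. Apply Proposition 4.2 with the procedure $\Phi_{j+1-b}$, which is already available. We may take
$$\beta_j=\max\{243B^3,\ K\beta_{j+1-b}\},\qquad K=18(2b+1)(J+1).$$

The algorithm returns $\Phi_J$ of the two inputs. Its ratio is at most
$$6(J+1)\cdot243\cdot2^{3b}\cdot K^{\lceil (J+1)/(b-1)\rceil}.$$
For $n\ge4$, the choice $b=1+\lceil\sqrt{\log n\log\log n}\,\rceil$ gives the claimed bound.

There are $O(n^2)$ table entries. Each needs polynomially many calls to some $\Phi_i$, and each call only solves matching problems using stored entries. The total time is polynomial. ∎

### 4.2 Forests with few big branches

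**Skeletons.** The *skeleton* $F^*$ is the forest formed by the big nodes of $F$. It has at most $B$ leaves, and so does $G^*$. Add a virtual root above each input forest. An alignment $A$ of $F^*$ and $G^*$ becomes a rooted tree when we adjoin the pair $o$ of virtual roots. Sums over the pairs of $A$ will include $o$.

For a big node or virtual root $v$, let $S(v)$ be the union of the maximal small subtrees below $v$. For a pair $p=(v,w)$, put
$$\Delta(p)=S(v)-S(w),\qquad R(p)=\Delta(p)-\sum_{q\text{ child of }p}\Delta(q).$$
The *region* of a matched node $v$ consists of the maximal small subtrees whose lowest matched ancestor is $v$. Thus $R(p)$ is the region of $v$ minus the region of $w$.

Let $k(A)$ be the number of unmatched skeleton nodes, and let $r(A)=\sum_p\|R(p)\|$.

**Lemma 4.3.** *Every $A$ satisfies $d(F,G)\le k(A)+r(A)$. Some $A$ satisfies $k(A)+r(A)\le3d(F,G)$. Removing pairs from $A$ does not increase $r(A)$.*

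*Proof.* The union of $A$ with optimal alignments of corresponding regions is an alignment of $F$ and $G$. This proves the first claim.

For the second, take an optimal alignment of $F$ and $G$ and remove the pairs with one big and one small node. By Lemma 3.2 its cost is now at most $3d(F,G)$. Let $A$ consist of its pairs of big nodes. Its other pairs join corresponding regions, since ancestry is preserved. Hence its cost is at least $k(A)+r(A)$.

Finally, removing a pair $p$ with parent $p'$ replaces $R(p)$ and $R(p')$ by their sum. ∎

**Tidy alignments.** We now describe a class of alignments over which we can optimize efficiently.

The *height* of a skeleton node is the number of nodes on a longest downward skeleton path starting there. A *segment* of a forest is a maximal set of nodes having the same leaves in their subtrees. It is an unbranched path. A forest with at most $B$ leaves has fewer than $2B$ segments.

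Fix integers $h,h'\ge0$. Let $F^h$ and $G^h$ consist of the skeleton nodes of height greater than $h$. A segment of $F^h$ or $G^h$ is *long* if it has more than $h'$ nodes, and its top node is then an *anchor*. The *compartments* of a node $v$ are the skeleton subtrees rooted at the highest anchors strictly below $v$. They are pairwise disjoint.

Call $A$ *tidy* for $(h,h')$ if the following holds for every pair $(v,w)$ with at least two children, including $o$. The first coordinates of the children lie in distinct compartments of $v$, and their second coordinates lie in distinct compartments of $w$.

**Lemma 4.4.** *Every alignment $A$ of the skeletons contains an alignment $A'$ that is tidy for some $(h,h')$ and satisfies $k(A')\le81B^3k(A)$.*

*Proof.* Write $k=k(A)$. The heights of two matched nodes differ by at most $k$.

*Step 1: choosing $h$.* The two skeletons have fewer than $4B$ segments in total. So there is $h\in\{0,2k,\dots,(4B-1)2k\}$ such that no top node of a segment has height in $(h,h+2k]$.

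Let $A_1$ be the restriction of $A$ to $F^h\times G^h$. Each skeleton has at most $B$ nodes of any given height, so
$$|A\setminus A_1|\le2Bh\le16B^2k.$$
A surviving node that has lost its partner has height in $(h,h+k]$. Hence $A_1$ leaves at most $k_1:=3Bk$ nodes of $F^h$ and $G^h$ unmatched.

Consider a segment of $F^h$ that contains a leaf. Its top node is a root or has a sibling, so it is also the top of a segment of $F^*$. Its height therefore exceeds $h+2k$. The segment then contains at least $k+1$ nodes of height greater than $h+k$. One of these is matched by $A$, and its partner lies in $G^h$. So every leaf segment of $F^h$ meets $A_1$, and the same holds for $G^h$.

*Step 2: pairing the segments.* By Step 1, the minimal matched nodes of $F^h$ are exactly the lowest matched nodes of its leaf segments. Two matched nodes therefore lie in the same segment if and only if they have the same minimal matched nodes in their subtrees. This condition is preserved by $A_1$.

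Thus $A_1$ induces a bijection between the segments that it meets on the two sides. The lengths of paired segments differ by at most $k_1$. An unpaired segment has length at most $k_1$.

*Step 3: choosing $h'$.* Choose $h'\in\{k_1,2k_1,\dots,4Bk_1\}$ such that no segment of $F^h$ or $G^h$ has length in $(h',h'+k_1]$. Every long segment is then paired with a long segment. Let $A'$ consist of the pairs of $A_1$ in long segments. We lose at most $2Bh'\le24B^3k$ further pairs, so
$$k(A')\le k+32B^2k+48B^3k\le81B^3k .$$

It remains to check tidiness. Suppose $(v,w)$ has at least two children in $A'$. None of their first coordinates lies in the segment of $v$, since such a node would be comparable with all the others. For the same reason, they lie in distinct segments. Every long segment meets $A'$, so no long segment lies strictly between the segment of $v$ and the segment of a child. The anchors of the children's segments are therefore distinct highest anchors below $v$. The same argument applies to $w$, and to the virtual roots. ∎

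*Proof of Proposition 4.2.* The term $\|R(p)\|$ depends on all the children of $p$ at once, so we replace it by a sum. For each pair $p$ with children, designate one child $p^+$ as its *heir*. If $p$ has no children, put $\Delta(p^+)=0$. Define the *score* of an alignment with heirs to be
$$k(A)+\sum_p\Big[\Phi\big(\Delta(p)-\Delta(p^+)\big)+\sum_{\substack{q\text{ child of }p\\ q\ne p^+}}\Phi\big(\Delta(q)\big)\Big].\tag{1}$$
Each argument of $\Phi$ here is a difference $P-Q$ of forests of the permitted form, and $\Phi(P-Q)$ means $\Phi(P,Q)$. We return the least score of a tidy alignment with heirs, minimized over $(h,h')$.

*Quality.* By the triangle inequality, every score is at least $k(A)+r(A)$, and hence at least $d(F,G)$.

Now take $A$ with $k(A)+r(A)\le3d(F,G)$, and let $A'$ be given by Lemma 4.4. In the tree $A'$, choose as heir a child whose subtree has the most leaves. This tree has at most $2^b$ leaves, so a downward path contains at most $b$ children that are not heirs. We have
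$$\|\Delta(p)-\Delta(p^+)\|\le\|R(p)\|+\sum_{q\ne p^+}\|\Delta(q)\|,$$
and $\Delta(q)$ is the sum of $R$ over the subtree of $A'$ at $q$. The score of $A'$ is therefore at most
$$k(A')+\alpha(2b+1)\,r(A')\le81B^3k(A)+\alpha(2b+1)\,r(A).$$
This gives the stated ratio.

*Running time.* It suffices to try $0\le h,h'\le|F|+|G|$. Fix these values. Let $p$ be $o$ or a pair of equally labelled big nodes. Among tidy alignments with heirs whose top pair is $p$, minimize the sum of the brackets in (1) minus twice the number of pairs strictly below $p$. Call the minimum $V(p)$. The least score is $|F^*|+|G^*|+V(o)$.

We compute $V$ from the bottom up, as the minimum over three cases.

- If $p$ has no children, the value is $\Phi(\Delta(p))$.
- If $p$ has one child $q_0$, the value is $\Phi(\Delta(p)-\Delta(q_0))+V(q_0)-2$. We try every pair $q_0$ strictly below $p$ in both coordinates.
- If $p$ has several children, we try every heir $q_0$ whose coordinates lie in compartments. To the preceding expression we add the least weight of a partial matching between the remaining compartments on the two sides. The weight of two compartments is the minimum of $\Phi(\Delta(q))+V(q)-2$ over the equally labelled pairs $q$ in them.

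The last case is a bipartite matching problem. The whole computation is therefore polynomial. ∎

## 5 Hardness of approximation

Section 5.1 introduces a convenient model of dendrograms. Section 5.2 gives a construction that multiplies a distance by a number that is hard to approximate. Iterating it proves the following theorem.

**Theorem 5.1.** *For dendrograms on at most $n$ points with integer merge times in $[0,n]$, approximating $d_E$ within any constant is NP-hard. For some $c>0$, a polynomial-time $2^{c\sqrt{\log n}}$-approximation would imply $\mathrm{NP}\subseteq\mathrm{DTIME}(N^{O(\log N)})$.*

We use the hardness of Max-Cut [4, 13] in the following form. There is a rational $\gamma\in(0,1]$ for which this problem is NP-hard: given a loopless multigraph $H$ with $m$ edges and a number $\mu_0\in[0,m]$, distinguish whether its maximum cut $\mu$ satisfies $\mu\ge\mu_0$ or $\mu\le\mu_0-\gamma m$.

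Fix such an $H$ without isolated vertices, and put
$$q=4m-2\mu .$$
Since $m/2\le\mu\le m$, we have $2m\le q\le3m$.

### 5.1 Coloured hierarchies

A *hierarchy* is a finite coloured set with partitions $P_1,\dots,P_\ell$, each refining the next, and positive integer weights $w_1,\dots,w_\ell$. Two hierarchies $U=(P_i)$ and $V=(Q_i)$ form a *pair* if they have the same weights and the same number of points of each colour. Define
$$\rho(U,V)=\min_\varphi\sum_iw_i\,\big|\varphi(P_i)\,\triangle\, Q_i\big|,$$
where $\varphi$ ranges over the colour-preserving bijections and $\triangle$ is the symmetric difference of sets of blocks.

**Lemma 5.2.** *Let $(U,V)$ be a pair with colours $1,\dots,C$, and let $\Lambda>\rho(U,V)$ be an integer. One can construct dendrograms $\theta,\theta'$ with $d_E(\theta,\theta')=\rho(U,V)$. They have twice as many points, and their merge times are integers at most $(C+1)\Lambda+\sum_iw_i$.*

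*Proof.* Replace each point of colour $c$ by two points that merge at time $c\Lambda$. From time $(C+1)\Lambda$ on, use the given partitions in order, the $i$-th for a duration $w_i$. Then merge everything.

A colour-preserving bijection gives an alignment of the same cost, by matching the blocks that correspond under it.

Conversely, take an alignment of cost less than $\Lambda$. In each window $[(c-1)\Lambda,c\Lambda)$, for $1\le c\le C+1$, there is a time at which it is a bijection. The last window gives a bijection $\varphi$ of the original points. In window $c$, a point consists of two blocks exactly when its colour is at least $c$. Since containment is respected, $\varphi$ preserves colours. For the same reason, blocks matched at later times correspond under $\varphi$. So the cost is at least $\rho(U,V)$. ∎

### 5.2 Multiplying distances

**Lemma 5.3.** *Let $(U,V)$ be a pair with $\delta=\rho(U,V)$. Given positive integers $D\ge\delta$ and $\Theta$, one can construct a pair $(U',V')$ such that*
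$$q\Theta\delta\le\rho(U',V')\le q\Theta\delta+24m^2D .$$
*It has $O(m^2\Theta^2)$ times as many points, and two additional partitions, of weights $4m\Theta D$ and $4mD$. The construction takes time polynomial in its output.*

The idea is to represent each vertex of $H$ by a long sequence of slowly changing clusters. These belong alternately to $U'$ and $V'$. Matching them forwards or backwards chooses a side of the cut.

*Proof.* **Construction.** A *box* is a copy of $U$ or of $V$, and we call this its *state*. Each box also has a *kind*, which is appended to the colours of its points. There is one kind for each vertex of $H$. There is also a kind $(e,\tau)$ for each edge $e$ and each *round* $\tau\in\{1,\dots,\Theta\}$.

Let $j$ be a vertex of degree $g_j$. List the kinds $(e,\tau)$ with $e$ incident to $j$, in increasing order of $\tau$, and write each kind twice in succession. The list has length $\ell_j=2\Theta g_j$.

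For $0\le t<\ell_j$, the *carrier* $(j,t)$ has one box for each position $1,\dots,\ell_j$ of this list. The first $t$ of these boxes have state $V$, and the others have state $U$. The carrier also has one box of kind $j$, in state $U$.

The hierarchy $U'$ contains the carriers with $t$ even, and $V'$ contains those with $t$ odd. Each has one more carrier, its *reservoir*, with two boxes of every kind $(e,\tau)$. These boxes have state $V$ in $U'$, and state $U$ in $V'$.

We keep the old partitions inside the boxes. Above them we add the partition into boxes, with weight $4m\Theta D$, and the partition into carriers, with weight $4mD$.

The two sides have equally many boxes of each kind, so they form a pair. Moreover,
$$\text{they have equally many boxes of each kind in state }V.\tag{2}$$
To see this, compare $(j,t)$ with $(j,t+1)$ for all even $t$. The carriers of $j$ in $V'$ have one extra box in state $V$ for each kind on the list of $j$. Each edge has two endpoints, and the reservoirs compensate for these two extra boxes.

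A bijection that does not map boxes onto boxes costs at least $4m\Theta D\ge q\Theta\delta$. Any other colour-preserving bijection induces a kind-preserving bijection of boxes. Say that a box is *flipped* if its image has the other state. Say that a carrier on either side is *broken* if it does not correspond to a carrier on the other side. For a given bijection of boxes, the least possible cost is
$$\delta\cdot\#\{\text{flipped boxes}\}+4mD\cdot\#\{\text{broken carriers}\}.\tag{3}$$

For a kind $(e,\tau)$ with $e=jj'$, let $y_j$ be the number of flips $U\to V$ minus the number of flips $V\to U$, counted among the boxes of this kind in unbroken carriers of $j$. Define $y_{j'}$ likewise. By (2), the other boxes of this kind have net count $-y_j-y_{j'}$. So the number of flips of this kind is at least
$$|y_j|+|y_{j'}|+|y_j+y_{j'}|.\tag{4}$$

**Upper bound.** Fix a maximum cut. For $j$ on one side, send $(j,t)$ to $(j,t+1)$, position by position. For $j$ on the other side, send $(j,t)$ to $(j,t-1)$ for $t\ge2$. Match the remaining boxes with as few flips as possible. Then (4) is attained for every kind $(e,\tau)$, and boxes of the vertex kinds are not flipped.

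On the first side, $y_j=1$. On the second, $y_j=-1$, except that $y_j=0$ for the last kind on the list. Hence (4) equals 2 for a cut edge, and it is at most 4 for any other edge. In total there are at most $q\Theta$ flips.

The graph has at most $2m$ vertices, so at most $2(2m+1)\le6m$ carriers are broken. Now apply (3).

**Lower bound.** Suppose that $u$ carriers are broken. Because of its box of kind $j$, an unbroken carrier of $j$ corresponds to another carrier of $j$. Counting only unbroken carriers $(j,t)$, put
$$x_j(i)=\#\{t\ge i:\ t\text{ odd}\}-\#\{t\ge i:\ t\text{ even}\}.$$
Position $i$ of $(j,t)$ has state $V$ exactly when $t\ge i$. So the kind at positions $i,i+1$, with $i$ odd, has $y_j=x_j(i)+x_j(i+1)$.

Call round $\tau$ *clean* if, for every $j$, all carriers $(j,t)$ with $2g_j(\tau-1)\le t<2g_j\tau$ are unbroken. At least $\Theta-u$ rounds are clean.

Along the positions of a clean round, $x_j$ takes the values $x,x-1,x,x-1,\dots$ for some integer $x$. Thus $y_j=2x-1$ is odd, and it is the same for all edges at $j$ in this round. The signs of the numbers $y_j$ define a cut of $H$. The quantity (4) is at least 2 for every edge, and at least 4 for an uncut edge. Each clean round therefore has at least $4m-2\mu=q$ flips.

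By (3), the cost is at least $q\delta(\Theta-u)+4mDu\ge q\Theta\delta$. ∎

*Proof of Theorem 5.1.* Fix $k\ge1$, and put
$$\eta=\gamma/4,\qquad\Theta=\lceil12m2^k/\eta\rceil,\qquad D_i=3(4m\Theta)^i .$$
Let $U_0$ and $V_0$ each have two points of one colour and one partition of weight 1. The two points share a block in $U_0$ and are separate in $V_0$, so $\rho(U_0,V_0)=3$. Obtain $(U_{i+1},V_{i+1})$ from $(U_i,V_i)$ by Lemma 5.3 with $D=D_i$.

We claim that $\delta_i=\rho(U_i,V_i)$ satisfies
$$3(q\Theta)^i\le\delta_i\le3\big((1+\eta)q\Theta\big)^i\qquad(0\le i\le k).\tag{5}$$
Assume this for some $i<k$. Since $2m\le q\le3m$ and $\eta\le1/4$, we get $\delta_i\le D_i\le2^i\delta_i$. So Lemma 5.3 applies, and its error term satisfies
$$24m^2D_i\le24m^22^k\delta_i\le\eta q\Theta\delta_i .$$
This proves (5) for $i+1$.

Let $q_0=4m-2\mu_0$. If $\mu\ge\mu_0$, then $q\le q_0$. If $\mu\le\mu_0-\gamma m$, then $q\ge q_0+2\gamma m\ge(1+2\eta)q_0$. By (5), the values of $\delta_k$ in these two cases are separated by known thresholds whose ratio is
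$$\Big(\frac{1+2\eta}{1+\eta}\Big)^k=2^{\Omega(k)} .$$

Apply Lemma 5.2 with $\Lambda=D_k+1$. The number of points, the merge times and the construction time are all at most $(m2^k)^{O(k)}$.

For constant $k$, this is a polynomial reduction with an arbitrarily large constant gap. For $k=\lceil\log m\rceil$, it has size $n=2^{O(\log^2m)}$ and gap $2^{\Omega(\sqrt{\log n})}$. ∎

Theorem 1.1 follows from Theorems 4.1 and 5.1, together with Propositions 2.4 and 2.5.

## 6 Discussion

Several questions remain.

1. **The exact exponent.** Can the factor $\sqrt{\log\log n}$ be removed from Theorem 1.1(a)? It comes from the sum over scales in Theorem 3.4 and from the choice of heirs in Proposition 4.2.

2. **An efficiently computable metric.** Our estimate vanishes exactly on isomorphic inputs, but it need not satisfy the triangle inequality. Is there a polynomial-time computable metric with the same distortion?

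3. **Bipersistence treegrams.** Comparing the whole two-parameter treegrams of [7], instead of their fibers, meets a further obstacle (compare [5]). Given a connected graph, take a point with function value 0 for each half-edge. Join half-edges at a common vertex by edges of length 2. Join the two halves of each edge by a path of three unit edges, whose inner points have value 1. For the shortest-path metric, the clusters at (function value, scale) $=(0,0)$, $(0,2)$ and $(1,1)$ correspond to the half-edges, the vertices and the edges. So any comparison that vanishes exactly on isomorphic bipersistence treegrams decides graph isomorphism. For which geometric classes of augmented metric spaces does Theorem 1.1(a) extend?

## A Missing details from Section 2

Let $t_1<\dots<t_r$ include all the times at which $\theta$ or $\theta'$ changes, and put $w_i=t_{i+1}-t_i$. The *level tree* of $\theta$ has a node labelled $i$ for each block of $\theta(t_i)$, with ancestry given by containment. Its root is at level $r$.

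In an alignment of treegrams, we may replace $M_t$ throughout $[t_i,t_{i+1})$ by a largest partial bijection that occurs there. We may also match the two single blocks for $t\ge t_r$. Neither change increases the cost. Hence $d_E$ is the least cost of an alignment of the level trees with matched roots, where an unmatched node at level $i$ costs $w_i$.

*Proof of Proposition 2.4.* Composing alignments shows that $d_E$ is a pseudometric on isomorphism classes.

Given monotone $f,g$ on one graph, match the blocks of $\theta_f(t)$ and $\theta_g(t)$ that are equal. Let $\Sigma_t$ be the set of vertices and edges that lie in exactly one of the two sublevel graphs. An unmatched component contains a member of $\Sigma_t$ or an endpoint of one. Each member accounts for at most three components. Since $\int|\Sigma_t|\,dt=\|f-g\|_1$, we get $d_E(\theta_f,\theta_g)\le3\|f-g\|_1$. By maximality, $d_E\le3d_1$.

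For the other inequality, note that a level tree is itself a graph with a monotone function realizing its merge tree. Give a node at level $i$ the value $t_i$, and give the edge to its parent the value $t_{i+1}$. Fix an optimal alignment, and apply the following operations to either tree for as long as possible.

- *Delete an unmatched leaf at level $i$.* This amounts to raising its value to $t_{i+1}$.
- *Merge two unmatched siblings at level $i$.* This amounts to adding an edge of value $t_{i+1}$ between them, which changes nothing, and then lowering its value to $t_i$.

Each operation moves the merge tree by at most $w_i$ in $d_1$. It preserves the alignment and reduces its cost by $w_i$.

At the end, consider a matched node $v$. The unmatched nodes whose lowest matched ancestor is $v$ form a single, possibly empty, path descending from $v$. The highest matched proper descendants of $v$ hang from $v$ or from this path, at positions fixed by their levels. The path stops at the parent of the lowest of them. So each final tree is determined by its matched nodes, their levels and their ancestry. The two final trees are therefore isomorphic, and $d_1\le d_E$. ∎

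*Proof of Proposition 2.5.* For (i), take the times $t_i$ to be $0,1,\dots,T$.

For (ii), use the at most $4n$ times of change. Let $Z=O(n^2)$ be the total number of nodes of the two level trees. Using tree isomorphism tests, find the least $w\in\{0,w_1,\dots,w_{r-1}\}$ for which the trees become isomorphic after deleting all levels with $w_i\le w$. Then $d_E\le Zw$. If $w=0$, we are done.

Otherwise $d_E\ge w$. Indeed, an alignment of smaller cost would be a bijection at every level with $w_i\ge w$, contrary to the choice of $w$.

Replacing each $w_i$ by $\min\{w_i,Zw\}$ does not change the optimum. Rounding the weights up to multiples of $\lambda=w/Z$ increases it by at most $w\le d_E$. Each weight is now at most $Z^2\lambda$. Divide all weights by $\lambda$ and apply (i). ∎

## References

[1] P. K. Agarwal, K. Fox, A. Nath, A. Sidiropoulos, Y. Wang. Computing the Gromov–Hausdorff distance for metric trees. *ACM Trans. Algorithms* 14, 2018.

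[2] T. Akutsu, D. Fukagawa, M. M. Halldórsson, A. Takasu, K. Tanaka. Approximation and parameterized algorithms for common subtrees and edit distance between unordered trees. *Theoret. Comput. Sci.* 470, 2013.

[3] S. Arora, L. Babai, J. Stern, Z. Sweedyk. The hardness of approximate optima in lattices, codes, and systems of linear equations. *J. Comput. Syst. Sci.* 54, 1997.

[4] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45, 1998.

[5] H. B. Bjerkevik, M. B. Botnan. Computational complexity of the interleaving distance. *SoCG*, 2018.

[6] H. B. Bjerkevik, M. B. Botnan. Computing $p$-presentation distances is hard. arXiv preprint, 2024.

[7] C. Cai, W. Kim, F. Mémoli, Y. Wang. Elder-rule-staircodes for augmented metric spaces. arXiv:2003.04523, 2020.

[8] R. Cardona, J. Curry, T. Lam, M. Lesnick. The universal $\ell^p$-metric on merge trees. *SoCG*, 2022.

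[9] D. Fukagawa, T. Akutsu, A. Takasu. Constant factor approximation of edit distance of bounded height unordered trees. *SPIRE*, 2009.

[10] M. Garofalakis, A. Kumar. XML stream processing using tree-edit distance embeddings. *ACM Trans. Database Syst.* 30, 2005.

[11] D. Morozov, K. Beketayev, G. Weber. Interleaving distance between merge trees. *TopoInVis*, 2013.

[12] R. Ostrovsky, Y. Rabani. Low distortion embeddings for edit distance. *J. ACM* 54, 2007.

[13] C. H. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. Syst. Sci.* 43, 1991.

[14] M. Pont, J. Vidal, J. Delon, J. Tierny. Wasserstein distances, geodesics and barycenters of merge trees. *IEEE Trans. Vis. Comput. Graph.* 28, 2022.

[15] D. D. Sleator, R. E. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.* 26, 1983.

[16] R. Sridharamurthy, T. B. Masood, A. Kamakshidasan, V. Natarajan. Edit distance between merge trees. *IEEE Trans. Vis. Comput. Graph.* 26, 2020.

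[17] F. Wetzels, M. Anders, C. Garth. Taming horizontal instability in merge trees: on the computation of a comprehensive deformation-based edit distance. *TopoInVis*, 2023.

[18] K. Zhang. A constrained edit distance between unordered labeled trees. *Algorithmica* 15, 1996.

[19] K. Zhang, T. Jiang. Some MAX SNP-hard results concerning unordered labeled trees. *Inform. Process. Lett.* 49, 1994.

[20] K. Zhang, R. Statman, D. Shasha. On the editing distance between unordered labeled trees. *Inform. Process. Lett.* 42, 1992.
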